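\documentclass[reqno,oneside,11pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\numberwithin{equation}{section}

\def\R{\mathbb R}\def\C{\mathbb C}\def\Z{\mathbb Z}
\def\A{\mathcal A}\def\PP{\mathcal P}\def\NN{\mathcal N}\def\V{\mathcal V}
\def\g{\mathfrak g}\def\p{\mathfrak p}\def\q{\mathfrak q}\def\n{\mathfrak n}\def\aa{\mathfrak a}
\def\Pro{{\sf Proj}}\def\Aut{{\sf Aut}}\def\Int{{\sf Int}}\def\SL{{\sf SL}}
\def\Lip{{\sf Lip}}\def\dev{{\sf dev}}\def\ad{{\sf ad}}\def\Ad{{\sf Ad}}\def\diag{{\sf diag}}

\begin{document}

\title[Non-metric projective groups]{On non-metric projective transformation groups: K\"ahler manifolds and algebraic actions}
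\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Yano--Obata conjecture on compact K\"ahler manifolds for arbitrary complex connections, with no compatible metric. We also prove the Lichnerowicz conjecture for algebraic actions, for every parabolic geometry with simple model. Both follow from one rigidity theorem for automorphisms that stretch curves boundedly.

\vspace{0.3cm}
\noindent{\sc R\'esum\'e.} Nous \'etablissons la conjecture de Yano--Obata pour toute connexion complexe sur une vari\'et\'e k\"ahl\'erienne compacte, ainsi que la conjecture de Lichnerowicz pour les actions alg\'ebriques sur les g\'eom\'etries paraboliques de mod\`ele simple.
\end{abstract}

\maketitle

\section{Introduction}

Manifolds are connected. Geometric structures are $C^\infty$, even when the underlying manifold is complex or algebraic.

\subsubsection{Projective and c-projective structures}
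A {\it projective structure} $[\nabla]$ is a class of torsion-free connections with the same unparameterized geodesics. On a complex manifold $(M,J)$ one takes torsion-free connections with $\nabla J=0$, and identifies $\nabla$ with $\nabla'$ when
$$\nabla'_uv-\nabla_uv=\Upsilon(u)v+\Upsilon(v)u-\Upsilon(Ju)Jv-\Upsilon(Jv)Ju$$
for some $1$-form $\Upsilon$. Such a class is a {\it c-projective} (or $h$-projective) structure. Every complex manifold of dimension $\geq2$ carries an infinite dimensional family of them. We write $\Pro^{Hol}(M,[\nabla])$ for the group of biholomorphisms preserving $[\nabla]$. A group is {\it essential} if it preserves no connection of the class. Compact groups are inessential, by averaging.

\subsubsection{The metric case}
The conjectures of Lichnerowicz and of Yano--Obata predict that large groups of this kind occur only on the sphere and on $\mathbb P^n(\C)$. For Riemannian Levi-Civita connections, Matveev \cite{Mat1} treated the identity component and Zeghib \cite{Ze2} the full group on compact manifolds; see also \cite{Mat2}. For K\"ahler metrics, the identity component was treated in \cite{MR, CEMN} and the full group in \cite{Ze2, MaN}. Indefinite signatures are studied in \cite{BMR}.

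These proofs all let the group act on the finite dimensional space of metrics compatible with $[\nabla]$. For a general connection there is no such metric.

\subsubsection{Beyond metrics}
Zeghib \cite{Ze2} raises the question of automorphism groups of non-metric projective connections. It is a case of the vague conjecture of D'Ambra and Gromov \cite{DG}, that rigid structures with a large group can be classified; see the survey \cite{Mel}.

The natural setting is that of {\it parabolic geometries}, the Cartan geometries modelled on a flag manifold $X=G/P$. In this paper the Lie algebra of $G$ is always simple. This covers projective and c-projective structures in dimension $\geq 2$, conformal structures of any signature in dimension $\geq3$, and non-degenerate CR structures.

In real rank one, a compact geometry with non-compact group is flat \cite{Fer, Ob, Sch, Fr1} (for regular geometries). In higher rank this fails, even for essential conformal and CR groups \cite{Fr2, CCM}. Positive results there have needed a large group \cite{BFM}, or a special fixed point \cite{NO, MeN}. We show that all counterexamples have a common feature: their automorphisms stretch short arcs to unbounded length. On K\"ahler or algebraic manifolds this can often be excluded.

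\subsection{Results: K\"ahler version}

\begin{theorem}\label{kaehler}
Let $M$ be a compact complex manifold of dimension $n\geq2$ that admits a K\"ahler metric, and let $[\nabla]$ be any c-projective structure on $M$. Then either $(M,[\nabla])$ is $\mathbb P^n(\C)$ with its standard structure, or the stabilizer in $\Pro^{Hol}(M,[\nabla])$ of each K\"ahler class is compact.
\end{theorem}

No relation between $\nabla$ and the K\"ahler metric is assumed. Nor is $\nabla$ assumed holomorphic, as it is in \cite{KO}, or real analytic.

\begin{corollary}[Yano--Obata without a metric]\label{YO}
Suppose $(M,[\nabla])$ is not the standard $\mathbb P^n(\C)$.

1) The kernel of the action of $\Pro^{Hol}(M,[\nabla])$ on $H^2(M,\Z)$ is compact. In particular the identity component is compact and inessential.

2) The whole group is compact if $M$ is Fano, or if $h^{1,1}(M)=1$.
\end{corollary}

In \cite{Ze2} it is asked what structure is preserved by a non-compact group of linear transformations of a submanifold $M^d\subset\mathbb P^N(\C)$. For $d\geq 2$, Theorem \ref{kaehler} shows that no c-projective structure is, unless $M\cong\mathbb P^d(\C)$. The next theorem excludes every curved parabolic geometry as well.

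\subsection{Algebraic actions}

Say that a parabolic geometry is a {\it quotient of the model} if it is flat and its developing map $\tilde M\to X$ is a covering. Thus $M=\Lambda\backslash\tilde X$ for a discrete group $\Lambda$.

\begin{theorem}\label{algebraic}
Let $\Gamma$ be a group of automorphisms of a parabolic geometry on a compact manifold $M$. Assume one of the following.

a) $M$ is a component of a non-singular real algebraic variety, and $\Gamma$ lies in a real algebraic group acting algebraically on this variety.

b) $M$ is K\"ahler, and $\Gamma$ acts holomorphically and fixes a K\"ahler class.

\noindent Then either $\Gamma$ is relatively compact in the automorphism group, or $M$ is a quotient of the model.
\end{theorem}

The group $\Gamma$ may be discrete, or cyclic. For real projective structures, the quotients of the model are the finite Riemannian quotients of the round sphere. For conformal structures, the theorem gives the pseudo-Riemannian Lichnerowicz conjecture for algebraic actions in every signature, including those where the unrestricted conjecture is false.

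\subsection{The stretch of an automorphism}

Fix any Riemannian metric $g$ on the compact manifold $M$, unrelated to the geometry. A {\it segment} is a $g$-geodesic arc of length at most $1$. The {\it stretch} of a diffeomorphism $f$ is
$$\ell(f)=\sup\{\,{\sf length}(f\circ c),\ {\sf length}(f^{-1}\circ c)\ :\ c \hbox{ a segment}\,\}.$$
It is usually much smaller than the Lipschitz constant $\Lip(f)$. For instance, it is bounded on the whole projective group of the round sphere.

\begin{theorem}\label{stretch}
Consider a parabolic geometry on a compact manifold $M$.

1) If it is not flat, there is a constant $C$ such that every automorphism satisfies
$$\log\Lip(f)\leq C\,(1+\ell(f)).$$

2) If $\ell$ is bounded on a set of automorphisms that is not relatively compact, then $M$ is a quotient of the model.
\end{theorem}

The Cartan connection need not be regular or normal. The logarithm in 1) is optimal, and Theorem \ref{kaehler} fails on non-K\"ahler manifolds (\S\ref{example}).

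\subsubsection*{About the proof}
Along a direction contracted by a divergent sequence, the curvature read in a parallel frame is almost a polynomial on a very long interval. Small stretch keeps this polynomial bounded, so it is constant. The flag geometry then forces the constant to be zero.

Several ingredients come from earlier work. Our stable bundle is a tractor version of Zeghib's approximately stable bundle \cite{Ze1}, computed with the holonomy sequences of Frances \cite{Fr1}. Polynomial behaviour of curvature along contracted curves was used near fixed points by Melnick and Neusser \cite{MeN}. The general position argument is a simple case of \cite{CGH}. The closest earlier statement that we know is that of Frances and Melnick \cite{FM}: automorphisms of a parabolic geometry that converge uniformly to a homeomorphism converge smoothly. Theorem \ref{stretch} replaces uniform convergence with a bound on lengths.

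\subsubsection*{What is not proved}
We do not decide whether a c-projective group on a K\"ahler manifold can be essential because of elements acting with infinite order on $H^{1,1}$. Such elements exist on flat tori, where they are affine. The Lorentzian Lichnerowicz conjecture is obtained only for groups of bounded stretch.

\subsubsection{Organization}
Flatness is proved in \S\S\ref{stable}--\ref{flatness} and completeness in \S\ref{completeness}. The stretch is estimated in \S\ref{proofs}.

\section{Actions on tractors, General considerations}\label{general}

From now on $M$ is compact. For this section see \cite{CS}, and \cite{CEMN} for the c-projective case.

\subsubsection{The geometry}
Let $\g$ be a real simple Lie algebra, possibly a complex one seen as real, with Killing form $\langle\,,\rangle$. Let $\p$ be a proper parabolic subalgebra. Dividing by the kernel of the adjoint action, we take $G$ open in $\Aut(\g)$, and $P$ open in the stabilizer of $\p$ in $G$. A parabolic geometry is a principal $P$-bundle $\pi:B\to M$ with a Cartan connection $\omega:TB\to\g$.

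Projective and c-projective structures are equivalent to such geometries, with $\g=\mathfrak{sl}_{n+1}(\R)$ and $\mathfrak{sl}_{n+1}(\C)$ respectively. The equivalence respects automorphisms and flatness.

\subsubsection{The adjoint tractor bundle}
This is $\A=B\times_P\g$. Each $b\in B$ over $x$ is a Lie algebra isomorphism $\g\to\A_x$, written $\xi\mapsto b\xi$. The formula $\Pi(b\xi)=d\pi(\omega_b^{-1}\xi)$ defines a surjection $\Pi:\A\to TM$, with kernel $\PP=B\times_P\p$.

The bundle $\A$ has a linear connection $D$. Along a curve $b(s)$ in $B$ it is given by
$$\frac{D}{ds}\,(b\,u)=b\,\big(u'+[\omega(b'),u]\big).$$
Its parallel transport $\tau_c$ along a curve $c$ preserves brackets. If $b(s)$ is an integral curve of the vector field $\omega^{-1}(\eta)$, then the parallel sections along $\pi b(s)$ are
\begin{equation}\label{parallel}
s\mapsto b(s)\,e^{-s\,\ad\eta}u,\qquad u\in\g .
\end{equation}
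In particular $b(s)\eta$ is parallel. Its image under $\Pi$ is the velocity of $\pi b(s)$.

We regard the curvature $d\omega+\frac12[\omega,\omega]$ as a section $\kappa$ of $\V=\Lambda^2\A^*\otimes\A$. It vanishes when one of its arguments lies in $\PP$. The geometry is flat when $\kappa=0$. The connection and transport induced on $\V$ are also denoted $D$ and $\tau$.

\subsubsection{Automorphisms}
An automorphism $f$ induces isomorphisms $F_x:\A_x\to\A_{f(x)}$ that preserve $\PP$, $D$ and $\kappa$, and satisfy $\Pi F_x=d_xf\,\Pi$. So for a curve $c$ from $x$ to $x'$,
\begin{equation}\label{transport}
F_{x'}=\tau_{f\circ c}\,F_x\,\tau_c^{-1}.
\end{equation}
Fix a Euclidean metric on $\A$. Since $M$ is compact, there is $C_0$ with
\begin{equation}\label{gronwall}
\|\tau_c^{\pm1}\|\leq e^{C_0\,{\sf length}(c)}\qquad\hbox{for every curve }c.
\end{equation}
Fix also a point $x_0$, a frame $b_0$ over it, and a compact set $B_0\subset B$ projecting onto $M$. For each $f$ write $f(b_0)=b\,p$, with $b\in B_0$ and $p\in P$. In the frames $b_0$ and $b$, the map $F_{x_0}$ is $p$.

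\begin{fact}\label{basic}
1) A set of automorphisms on which $\|F_{x_0}\|$ is bounded is relatively compact.

2) There is $C_1$ such that, for all $f$ and $x$,
$$\|F_x^{\pm1}\|\leq e^{C_1(1+\ell(f))}\,\|F_{x_0}^{\pm1}\|.$$
\end{fact}

\begin{proof}
The group $P$ is closed in ${\sf End}(\g)$, so in 1) the points $f(b_0)$ stay in a compact set. The orbit map $f\mapsto f(b_0)$ is a closed embedding \cite[I.3.2]{Ko}, which proves 1).

Any $x$ is joined to $x_0$ by a bounded number of segments. So 2) follows from (\ref{transport}) and (\ref{gronwall}).
\end{proof}

\section{The stable bundle}\label{stable}

\subsubsection{Hypothesis}
In \S\S\ref{stable}--\ref{completeness}, $f_k$ is a sequence of automorphisms such that
\begin{equation}\label{hyp}
t_k:=\log\|F_{k,x_0}\|\to\infty,\qquad \ell(f_k)=o(t_k).
\end{equation}

\subsubsection{Cartan decomposition}
For the structure theory used below see \cite{Kn}. Let $\theta$ be a Cartan involution of $\g$, and $K\subset\Aut(\g)$ its centralizer. Let $\aa$ be a maximal abelian subspace of its $(-1)$-eigenspace. Write $\g=\g_0\oplus\bigoplus\g_\alpha$ for the restricted root decomposition. For $H\in\aa\setminus\{0\}$, put
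$$\n_H=\bigoplus_{\alpha(H)<0}\g_\alpha,\qquad \q_H=\n_H^\perp=\g_0\oplus\bigoplus_{\alpha(H)\leq0}\g_\alpha .$$
So $\q_H$ is a proper parabolic subalgebra, with nilradical $\n_H\neq0$.

Let $p_k\in P$ represent $F_{k,x_0}$ as above. Write $p_k=m'_k\,e^{\ad H_k}\,m_k$, with $m_k,m_k'\in K$ and $H_k\in\aa$. For a $K$-invariant Euclidean norm,
$$\log\|p_k\|=\log\|p_k^{-1}\|=\max_\alpha\alpha(H_k)=t_k+O(1).$$
After passing to a subsequence, $m_k\to m$ and $H_k/t_k\to H\neq0$. Fact \ref{basic} gives
\begin{equation}\label{size}
\|F_{k,x}^{\pm1}\|\leq e^{t_k+o(t_k)}\qquad\hbox{for every }x.
\end{equation}

\subsubsection{Stable tractors}
Call $\xi\in\A_x$ {\it stable} if there are $c>0$ and a sequence $\xi_k\to\xi$ in $\A_x$ such that $|F_{k,x}\xi_k|\leq e^{-ct_k}$ for large $k$. Let $\NN_x$ be the set of stable elements of $\A_x$.

\begin{fact}\label{N}
$\NN$ is a smooth parallel subbundle of $\A$. For each frame $b$ over $x$, the subspace $b^{-1}\NN_x$ is the image of $\n_H$ under an automorphism of $\g$.
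\end{fact}

\begin{proof}
We first show that $b_0^{-1}\NN_{x_0}=m^{-1}\n_H$. If $\xi\in m^{-1}\n_H$, the sequence $\xi_k=m_k^{-1}m\xi$ shows that $b_0\xi$ is stable.

If $\xi\notin m^{-1}\n_H$, then $m\xi$ has a non-zero component in some $\g_\alpha$ with $\alpha(H)\geq0$, where we allow $\alpha=0$. For any $\xi_k\to\xi$, the same component of $m_k\xi_k$ stays away from $0$. Hence $|p_k\xi_k|\geq e^{\alpha(H_k)-O(1)}\geq e^{-o(t_k)}$, and $b_0\xi$ is not stable.

Now let $c$ be a segment from $x$ to $x'$. By (\ref{transport}), (\ref{gronwall}) and (\ref{hyp}),
$$|F_{k,x'}\tau_c\xi_k|=|\tau_{f_k\circ c}F_{k,x}\xi_k|\leq e^{o(t_k)}|F_{k,x}\xi_k| .$$
So $\tau_c\NN_x\subset\NN_{x'}$, and reversing $c$ gives equality. Using the segments issued from one point, we see that $\NN$ is a smooth subbundle. It is parallel because every direction is tangent to a segment. The last assertion holds since transport preserves brackets.
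\end{proof}

\section{The curvature along stable directions}\label{interpolation}

We use an elementary inequality of Landau--Kolmogorov type.

\begin{lemma}\label{landau}
For each $r\geq2$ there is $A_r$ such that every $C^r$ map $\phi$ from an interval $[0,R]$ to a Euclidean space satisfies
$$|\phi'(0)|\leq A_r\big(R^{-1}\sup|\phi|+R^{r-1}\sup|\phi^{(r)}|\big).$$
\end{lemma}

\begin{proof}
By scaling, assume $R=1$. The Taylor polynomial $T$ of degree $r-1$ at $0$ differs from $\phi$ by at most $\sup|\phi^{(r)}|$. On polynomials of degree $<r$, $|T'(0)|$ is bounded by a constant times $\sup_{[0,1]}|T|$.
\end{proof}

\begin{proposition}\label{key}
For every $x\in M$ and $v\in\Pi(\NN_x)$, we have $D_v\kappa=0$.
\end{proposition}

\begin{proof}
Write $v=\Pi\xi$ with $\xi$ stable, and take $\xi_k\to\xi$ as in the definition. Put $v_k=\Pi\xi_k$, $y_k=f_k(x)$ and $w_k=d_xf_k(v_k)$. Then $v_k\to v$. After decreasing $c$, we have $|w_k|\leq e^{-ct_k}$ for large $k$.

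Let $R_k=e^{ct_k/2}$. For $s\in[0,R_k]$ define
$$a_k(s)=\exp_{y_k}(sw_k),\qquad c_k(s)=f_k^{-1}(a_k(s)),$$
where $\exp$ is the exponential map of $g$. The curve $a_k$ is a segment, so $c_k$ has length at most $\ell(f_k)$. Also $c_k(0)=x$ and $c_k'(0)=v_k$.

Let $\phi_k(s)\in\V_x$ be $\kappa(c_k(s))$, transported back to $x$ along $c_k$. Then $\phi_k'(0)=D_{v_k}\kappa$. We estimate $\phi_k$ in two ways.

{\it At the source.} By (\ref{gronwall}) and (\ref{hyp}),
$$\sup|\phi_k|\leq e^{3C_0\ell(f_k)}\max_M|\kappa|\leq e^{o(t_k)}.$$

{\it At the target.} For $w\in T_yM$, let $\Phi(w)\in\V_y$ be $\kappa(\exp_yw)$, transported back to $y$ along $s\mapsto\exp_y(sw)$. The map $\Phi$ is smooth on $TM$ and does not depend on $k$. Its vertical derivatives of each order are therefore bounded on the unit ball bundle.

Since $f_k$ preserves $D$ and $\kappa$, we have
$$\phi_k(s)=F_{k,x}^{-1}\cdot\Phi(sw_k).$$
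By (\ref{size}), $F_{k,x}^{-1}$ acts on $\V$ with norm at most $e^{4t_k}$ for large $k$. Hence, for each $r$,
$$\sup|\phi_k^{(r)}|\leq A'_r\,e^{4t_k}|w_k|^r\leq A'_r\,e^{(4-rc)t_k}.$$

Lemma \ref{landau} now gives
$$|D_{v_k}\kappa|\leq A_r\Big(e^{-ct_k/2+o(t_k)}+A'_r\,e^{(4-(r+1)c/2)\,t_k}\Big).$$
Fix $r\geq 2$ with $r>8/c$. Both terms tend to $0$, so $D_v\kappa=0$.
\end{proof}

\section{Vanishing of the curvature}\label{flatness}

\subsection{An algebraic lemma}
Here we use the simplicity of $\g$.

\begin{lemma}\label{algebra}
Let $\n$ be the image of $\n_H$ under an automorphism, and assume $\n\cap\p^\perp=0$. If a subspace $W\subset\g$ satisfies $e^{\ad\xi}W\subset\p^\perp$ for all $\xi\in\n$, then $W=0$.
\end{lemma}

\begin{proof}
We first recall why the centralizer of $\n$ is contained in $\n$. For this we may take $\n=\n_H$. The centralizer is $\ad H$-invariant, so consider a non-zero element $\eta$ of it with $[H,\eta]=\lambda\eta$.

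If $\lambda>0$, then $\theta\eta\in\n$ and $\langle H,[\eta,\theta\eta]\rangle=\lambda\langle\eta,\theta\eta\rangle\neq0$, which is impossible.

If $\lambda=0$, then $\ad\eta$ preserves $\theta\n$, which is dual to $\n$ for the Killing form. So $\eta$ also centralizes $\theta\n$. The subalgebra generated by $\n$ and $\theta\n$ is a non-zero ideal, hence equals $\g$. Thus $\eta$ is central, which is again impossible. Therefore $\lambda<0$ and $\eta\in\n$.

The maps $e^{\ad\xi}$, $\xi\in\n$, form a unipotent group. The translates of $W$ under this group span an invariant subspace of $\p^\perp$. If $W\neq0$, Engel's theorem gives a non-zero vector of this subspace that centralizes $\n$. That vector lies in $\n\cap\p^\perp=0$, a contradiction.
\end{proof}

\subsection{General position}

\begin{fact}\label{generic}
The set $M_0=\{x:\NN_x\cap\PP_x^\perp=0\}$ is dense in $M$.
\end{fact}

\begin{proof}
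Let $b$ be a frame over $x$ and $\n=b^{-1}\NN_x$. For small $\eta\in\g$, let $b_\eta$ be the image of $b$ under the time one flow of $\omega^{-1}(\eta)$. By (\ref{parallel}), $\NN$ is read in the frame $b_\eta$ as $e^{-\ad\eta}\n$.

For $h$ in the group $\Int(\g)$ of inner automorphisms, the condition $h\n\cap\p^\perp=0$ means $h(\n^\perp)+\p=\g$. By the Bruhat decomposition, it holds for some $h$. It therefore fails only on a proper analytic subset of the connected group $\Int(\g)$. Hence $\pi(b_\eta)\in M_0$ for arbitrarily small $\eta$.
\end{proof}

\subsection{Full vanishing}

\begin{proposition}\label{flat}
Under hypothesis (\ref{hyp}), the geometry is flat.
\end{proposition}

\begin{proof}
Identify $\A_x^*$ with $\A_x$ by the Killing form. Let $W_x\subset\A_x$ be the span of the linear forms $\langle\kappa(\cdot,\eta),\zeta\rangle$, for $\eta,\zeta\in\A_x$. Since $\kappa$ vanishes on $\PP$, we have $W_x\subset\PP_x^\perp$.

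Take $x\in M_0$ and a frame $b$ over $x$. Put $\n=b^{-1}\NN_x$ and $W=b^{-1}W_x$. For $\xi\in\n$, let $b(s)$ be the integral curve of $\omega^{-1}(\xi)$ through $b$, and $c=\pi\circ b$.

The section $b(s)\xi$ is parallel, so it stays in $\NN$. Thus $c$ is tangent to $\Pi(\NN)$. By Proposition \ref{key}, $\kappa$ is parallel along $c$, and so is $W_{c(s)}$. By (\ref{parallel}),
$$e^{-s\,\ad\xi}W=b(s)^{-1}W_{c(s)}\subset\p^\perp$$
for small $s$. The map $e^{-s\,\ad\xi}$ is polynomial in $s$, so this inclusion holds for all $s$.

Lemma \ref{algebra} gives $W=0$, that is $\kappa(x)=0$. By Fact \ref{generic}, $\kappa=0$ everywhere.
\end{proof}

\subsubsection*{Proof of Theorem \ref{stretch}, part 1}
Up to an additive constant, $\log\Lip(f)$ is at most $\log\max_x\|F_x\|$. So if the inequality fails for every $C$, Fact \ref{basic} provides a sequence with $t_k\geq k(1+\ell(f_k))$. This sequence satisfies (\ref{hyp}), and the geometry is flat by Proposition \ref{flat}. \qed

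\section{Completeness: end of the proof of Theorem \ref{stretch}}\label{completeness}

Under the assumption of part 2, Fact \ref{basic} gives a sequence with $t_k\to\infty$ and $\ell(f_k)\leq\ell_0$ for some constant $\ell_0$. So the geometry is flat. It remains to prove that the developing map is a covering.

\subsubsection{Notation}
On the universal cover $\tilde M$, parallel transport identifies $\A$ with $\tilde M\times\g$. The developing map is $\dev(x)=\PP_x\subset\g$. It is a local diffeomorphism to the flag manifold $X$, seen as an $\Int(\g)$-conjugacy class of parabolic subalgebras. Each $\xi\in\g$ gives a vector field $\Pi\xi$ on $\tilde M$, which is the pull-back of the fundamental field of $\xi$ on $X$.

The bundle $\NN$ becomes a constant subalgebra. We choose the identification so that it is $\n=\n_H$. Put $\q=\q_H$. Let $N$, $Q$ and $L$ be the connected subgroups of $\Int(\g)$ whose Lie algebras are $\n$, $\q$ and the centralizer of $H$. Then $Q=NL$. Distances in $\tilde M$ refer to the lift of $g$, so closed balls are compact.

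\subsection{Orbits of the nilradical}

\begin{fact}\label{orbits}
For $\xi\in\n$, the field $\Pi\xi$ is complete on $\tilde M$. The orbit of any point $x$ stays within distance $\ell_0$ of $x$.
\end{fact}

\begin{proof}
Lift the $f_k$ to $\tilde M$, and choose $\xi_k\to\xi$ with $|F_{k,x}\xi_k|\to0$. The map $f_k$ sends $\Pi\xi_k$ to $\Pi\eta_k$, where $\eta_k$ is the parallel section equal to $F_{k,x}\xi_k$ at $f_k(x)$. By (\ref{gronwall}), the supremum of $|\eta_k|$ on the unit ball around $f_k(x)$ tends to $0$.

Fix $R>0$. For large $k$, the $\eta_k$-orbit of $f_k(x)$ stays in that unit ball for times $|s|\leq R$. Each point of the ball is joined to the centre by a segment. So $f_k^{-1}$ maps the ball into the closed ball $\bar B(x,\ell_0)$.

Thus the $\xi_k$-orbit of $x$ exists and stays in $\bar B(x,\ell_0)$ for $|s|\leq R$. This ball is compact, so the same holds for the limit field $\Pi\xi$.
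\end{proof}

\subsection{Lifting paths of $Q$}

Choose a system of positive roots containing those with $\alpha(H)>0$. Let $z_0\in X$ be the subalgebra that contains $\g_0$ and all positive root spaces. Let $\mathcal W$ be the Weyl group, and $s_\alpha$ the reflection in $\alpha$.

Each $z\in\mathcal Wz_0$ is the sum of $\g_0$ and some full root spaces, and contains at least one of $\g_{\pm\alpha}$ for every $\alpha$. Define
$$E_z=\{(q,x)\in Q\times\tilde M:\dev(x)=q\,z\}.$$
The projection $E_z\to Q$ is a local diffeomorphism.

\begin{fact}\label{weyl}
The manifolds $E_z$, $z\in\mathcal Wz_0$, are all isomorphic over $Q$.
\end{fact}

\begin{proof}
{\it Step 1: the reflections $s_\alpha$ with $\alpha(H)<0$ generate $\mathcal W$.} The span of these roots is invariant under every reflection. Since $\mathcal W$ acts irreducibly, this span is $\aa^*$.

So a root $\beta$ with $\beta(H)=0$ is non-orthogonal to some $\alpha$ with $\alpha(H)<0$. Then $\gamma=s_\alpha\beta$ satisfies $\gamma(H)\neq0$, and $s_\beta=s_\alpha s_\gamma s_\alpha$.

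{\it Step 2: $E_z\cong E_{s_\alpha z}$ when $\alpha(H)<0$.} If $z$ contains both $\g_{\pm\alpha}$, then $s_\alpha z=z$. Otherwise, after exchanging $z$ and $s_\alpha z$ if needed, $z$ contains $\g_{-\alpha}$ and not $\g_\alpha$.

Take $\xi\in\g_\alpha\setminus\{0\}$. The elements $\xi$ and $\theta\xi$ generate an action of $\SL_2(\R)$, and the orbit of $z$ is a projective line. On this line, $\sigma(s)=\exp(s\xi)z$, $s\in[0,\infty]$, is an arc from $z$ to $s_\alpha z$. For $q\in Q$, the arc $q\sigma$ is the closure of a half-orbit of $\Ad(q)\xi\in\n$.

The arc $q\sigma$ lifts to $\tilde M$ from any point over $qz$. Indeed, by Fact \ref{orbits} the half-orbit lifts and stays in a compact set. The limit set of the lift is connected and lies in the discrete fibre over $qs_\alpha z$, so it is a single point.

The arc also lifts from any point over $qs_\alpha z$. One lifts a short final piece by a local inverse of $\dev$, and then follows the complete flow backwards.

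Lifts under a local diffeomorphism are unique and depend continuously on parameters. So passing from one end of the lift to the other is a homeomorphism $E_z\to E_{s_\alpha z}$ over $Q$. It is a diffeomorphism because both projections to $Q$ are local diffeomorphisms.
\end{proof}

\begin{fact}\label{covering}
The projection $E_{z_0}\to Q$ is a covering.
\end{fact}

\begin{proof}
Let $\eta\in\q\cap z$. The left-invariant field of $\eta$ on $Q$ lifts to a complete field on $E_z$, whose flow is $(q,x)\mapsto(q\exp(s\eta),x)$. By Fact \ref{weyl}, its lift to $E_{z_0}$ is complete too.

Each root space, and $\g_0$, lies in some $z\in\mathcal Wz_0$. So $\q$ has a basis $\eta_1,\dots,\eta_d$ whose lifts to $E_{z_0}$ are complete. Composing their flows, we see that a small chart $(s_i)\mapsto q\exp(s_1\eta_1)\cdots\exp(s_d\eta_d)$ at any $q\in Q$ is evenly covered.
\end{proof}

\subsection{End of the proof}

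The group $Q$ contains the exponentials of all negative root spaces. By the Bruhat decomposition, $O=Qz_0$ is open and dense in $X$. Its complement is the analytic set $\{z:\q+z\neq\g\}$.

The orbit $Z=Lz_0$ is a flag manifold of $L$, hence compact, and $O=NZ$. The map $\varpi:O\to Z$, $nz\mapsto z$, is well defined, because $z=\lim_{t\to+\infty}\exp(tH)nz$. It is semialgebraic.

Choose an analytic Riemannian metric on $X$, and let $h$ be its pull-back to $\tilde M$. We show that $h$ is complete. By the Hopf--Rinow theorem, it is enough to consider geodesics issued from one point of $\dev^{-1}(O)$. Suppose that such a geodesic $\gamma$ has a maximal interval $[0,s_1)$ with $s_1<\infty$.

The curve $c=\dev\circ\gamma$ extends to an analytic geodesic of $X$, and $c(0)\in O$. So $c(s)\in O$ on some interval $[s_0,s_1)$. On this interval $\varpi\circ c$ is a globally subanalytic curve in the compact set $Z$, so it has a limit at $s_1$ \cite{DM}. Lifting paths in the bundles $L\to Z$ and $Q\to O$, we can write
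$$\varpi(c(s))=l(s)z_0,\qquad c(s)=\exp(\xi(s))\,\varpi(c(s)).$$
Here $l:[s_0,s_1]\to L$ and $\xi:[s_0,s_1)\to\n$ are continuous.

Let $\bar\gamma(s)$ be the image of $\gamma(s)$ under the time one flow of $-\Pi\xi(s)$. Then $\bar\gamma$ is a continuous lift of $l(s)z_0$. By Fact \ref{covering}, it extends continuously to $s_1$. By Fact \ref{orbits}, $\gamma(s)$ is within distance $\ell_0$ of $\bar\gamma(s)$.

So $\gamma$ stays in a compact set and extends beyond $s_1$, a contradiction. Hence $h$ is complete, and the local isometry $\dev$ is a covering. This proves Theorem \ref{stretch}. \qed

\section{The algebraic and K\"ahler cases: Proof of Theorems \ref{algebraic} and \ref{kaehler}}\label{proofs}

\subsection{Subanalytic families}

We use the following facts on globally subanalytic sets, which go back to Gabrielov; see \cite{DM}. This class contains the semialgebraic sets and the compact semianalytic sets. It is stable under Boolean operations, products and projections. If $Y\subset\R^a\times\R^b$ is globally subanalytic, then the number of connected components of the fibres $Y_t$, $t\in\R^a$, is bounded.

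Let $M$ be a compact real analytic manifold, embedded analytically in some $\R^e$, and let $g$ be the induced metric. Call a set $S$ of diffeomorphisms a {\it subanalytic family} if there is a globally subanalytic $Y\subset\R^a\times M\times M$ such that the graph of each $f\in S$ is a fibre $Y_t$.

\begin{fact}\label{tame}
The stretch is bounded on a subanalytic family.
\end{fact}

\begin{proof}
The inverses also form a subanalytic family, so it is enough to bound the length of $f\circ c$. Segments are the curves $c_v(s)=\exp(sv)$, with $|v|\leq1$ and $s\in[0,1]$. The map $(v,s)\mapsto c_v(s)$ is analytic on a compact semianalytic domain.

For each coordinate $y_i$ of $\R^e$, the set
$$\{(t,v,\rho,s):\ (c_v(s),y)\in Y_t\hbox{ for some $y$ with }y_i=\rho\}$$
is therefore globally subanalytic. Its fibres over $(t,v,\rho)$ have at most $\nu$ components, for some $\nu$.

Hence, for $f\in S$, the smooth function $u=y_i\circ f\circ c_v$ takes each regular value at most $\nu$ times. By Sard's theorem and the change of variables formula,
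$$\int_0^1|u'|\,ds=\int\#u^{-1}(\rho)\,d\rho\leq\nu\,{\sf diam}(M).$$
Summing over $i$ bounds the length.
\end{proof}

\begin{fact}\label{cycles}
The biholomorphisms of a compact K\"ahler manifold $(M,\Omega)$ that fix the class $[\Omega]$ form a subanalytic family.
\end{fact}

\begin{proof}
Let $n=\dim_\C M$. The graph of such an $f$ is an analytic cycle in $M\times M$, of volume
$$\frac1{n!}\int_M(\Omega+f^*\Omega)^n=\frac{2^n}{n!}\int_M\Omega^n .$$
The compact $n$-cycles of $M\times M$ form a reduced complex space $\mathcal C$, and the incidence set $\{(t,y):y\in|t|\}$ is analytic in $\mathcal C\times M\times M$ \cite{Ba}. The cycles of volume at most a given constant form a compact subset of $\mathcal C$ \cite{Li, Fu}.

Cover this compact subset by finitely many pieces, each the intersection of a local model of $\mathcal C$ with a closed ball. Over each piece, the incidence set is compact and semianalytic. Place the pieces disjointly in one $\R^a$, and take for $Y$ the union of these incidence sets.
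\end{proof}

\subsubsection*{Proof of Theorem \ref{algebraic}}
In case a), the graph of the action is semialgebraic, so $\Gamma$ is a subanalytic family. In case b), this is Fact \ref{cycles}. By Fact \ref{tame}, $\ell$ is bounded on $\Gamma$. Apply part 2 of Theorem \ref{stretch}.

For a real projective structure, $\tilde X=\mathbb S^n$. So $\pi_1(M)$ is a finite group of projective transformations of the sphere, and is conjugate into ${\sf O}(n+1)$. \qed

\subsubsection*{Proof of Theorem \ref{kaehler}}
The stabilizer $\Gamma$ of a K\"ahler class is a closed subgroup of $\Pro^{Hol}(M,[\nabla])$. If it is not compact, Theorem \ref{algebraic} shows that $M$ is a quotient of the model. This model is $\mathbb P^n(\C)$, which is simply connected. So $M$ is the quotient of the standard $\mathbb P^n(\C)$ by a group of biholomorphisms acting freely. Every biholomorphism of $\mathbb P^n(\C)$ has a fixed point, so this group is trivial. \qed

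\subsubsection*{Proof of Corollary \ref{YO}}
The kernel in 1) is closed, contains the identity component, and fixes every K\"ahler class. In 2), the whole group fixes a K\"ahler class. If $M$ is Fano, this class is $c_1(M)$. If $h^{1,1}=1$, it is the unique K\"ahler class of volume one. \qed

\section{Sharpness: a Hopf manifold}\label{example}

Let $\mathbb K$ be $\R$ or $\C$, and $n\geq3$. On $\mathbb K^n$, consider Egorov's connection \cite{Eg}, whose only non-zero Christoffel symbol is $\Gamma^1_{22}=x_3$. It satisfies $R(\partial_3,\partial_2)\partial_2=\partial_1$, and its Ricci tensor vanishes. So its projective (for $\mathbb K=\C$, c-projective) Weyl tensor is non-zero.

This connection is preserved by $\diag(\lambda_1,\dots,\lambda_n)$ whenever $\lambda_1=\lambda_2^2\lambda_3$. It therefore descends to the compact manifold
$$M=(\mathbb K^n\setminus\{0\})/\langle\delta\rangle,\qquad\delta=\diag(8,2,\dots,2),$$
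where it is invariant under $f_t=\diag(e^t,1,e^t,1,\dots,1)$. At the fixed point $(0,1,0,\dots,0)$, the derivative of $f_t$ has the eigenvalue $e^t$. So the flow is not relatively compact, and $\log\Lip(f_t)\geq t$. With $\mathbb K=\C$, this shows that the K\"ahler assumption is needed in Corollary \ref{YO}.

Now take an analytic metric $g$ on $M$, and a compact semialgebraic set $U\subset \mathbb K^n\setminus\{0\}$ whose $\delta$-translates cover $\mathbb K^n\setminus\{0\}$. Segments lift into a fixed compact subset of $\mathbb K^n\setminus\{0\}$. For $t\geq0$, their images under $f_t^{\pm1}$ meet $O(1+t)$ of the sets $\delta^jU$.

The part lying in $\delta^jU$ has the same length as the part in $U$ of the image under the linear map $\delta^{-j}f_t^{\pm1}$. Linear maps form a semialgebraic family, so the proof of Fact \ref{tame} bounds this length independently of $j$ and $t$. Thus $\ell(f_t)=O(1+t)$. Both sides of the inequality in Theorem \ref{stretch} therefore have order $t$, and the logarithm cannot be improved.

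\end{document}
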